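\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Mb}{\overline{M}}
\newcommand{\pD}{{}^{p}\!D}
\newcommand{\pH}{{}^{p}\!H}
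\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

\title[Stability and Lefschetz theorems for Chow varieties]{Homotopy stability and Lefschetz theorems for Chow varieties of curves on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X_d=C_{1,d}(\PP^3)$ be the Chow variety of space curves of degree $d$, and embed $X_{d-1}$ in $X_d$ by adding a line.
We prove that the homotopy and integral homology groups of the pair $(X_d,X_{d-1})$ vanish in degrees below $2d/5$.
Thus $X_d$ approximates $K(\ZZ,2)\times K(\ZZ,4)$ in a range that grows linearly with $d$, and linear growth is the best possible.
This solves Lawson's stability problem for space curves, up to the value of the constant.
The range $2d$, which has been asserted in the literature for all Chow varieties of projective spaces, is shown to be false in general.
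Our method also gives a local result on every smooth projective threefold:
near a reduced curve, the local cohomology of the Chow variety vanishes in a range proportional to the anticanonical degree,
whatever the genus and singularities of the curve.
With a correction for multiple components, this yields a Lefschetz hyperplane theorem for these Chow varieties.
\end{abstract}

\maketitle

\section{Introduction}

We work over $\CC$.
Chow varieties carry their reduced structure and their classical topology.
Homology has integer coefficients unless a field is displayed, and $b_j$ is the $j$-th Betti number.

Write $C_{p,d}(\PP^n)$ for the variety of effective $p$-cycles of degree $d$ in $\PP^n$.
Addition of a fixed $p$-plane defines closed embeddings
$$
s:C_{p,d-1}(\PP^n)\longrightarrow C_{p,d}(\PP^n).
$$
Lawson~\cite{Lawson} proved that the union $\cC_p(\PP^n)$ of these varieties has the homotopy type of
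$$
K(\ZZ,2)\times K(\ZZ,4)\times\cdots\times K(\ZZ,2n-2p).
$$
This computes the topology of an individual Chow variety in a range only if the sequence is \emph{stable},
that is, if the connectivity of $s$ tends to infinity with $d$.
Stability is classical for zero-cycles and evident for divisors.
The first remaining case is that of curves in $\PP^3$.

Lawson conjectured that $C_{p,d}(\PP^n)\to\cC_p(\PP^n)$ is always $2d$-connected.
This is stated as a theorem in~\cite{Hu}, and it underlies the stable ranges used in~\cite{ChenHuChow,ChenHuLawson,ChenHuOdd}.
An elementary example shows that the statement is incorrect.

\begin{proposition}\label{prop:veronese}
For $(p,n,d)=(14,119,16384)$, the map $s$ is not surjective on $H_{28350}$.
Since $28350<2(d-1)$, the inclusions $C_{p,e}(\PP^n)\to\cC_p(\PP^n)$ for $e=d-1$ and $e=d$ cannot both be $2e$-connected.
\end{proposition}

The argument of~\cite{Hu} places no restriction on $p$ and $n$, so it cannot be relied on.
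We know of no other proof of stability, in any range tending to infinity, for any pair with $1\leq p\leq n-2$.

Set
$$
X_d=C_{1,d}(\PP^3),\qquad X_\infty=\cC_1(\PP^3)\simeq K(\ZZ,2)\times K(\ZZ,4).
$$
Chen and Hu~\cite{ChenHuOdd} recently showed, independently of~\cite{Hu}, that moduli spaces of curves contribute to the cohomology of $X_d$.
For $d\geq13$ they found classes in $H^{8d-37}(X_d,\mathbb{Q})$ that are not of Tate type.
The variety $X_d$ contains curves whose genus is of order $d^2$, with no bound on their singularities as $d$ grows.
Our first result says that none of this is visible in a fixed degree.

\begin{theorem}\label{thm:stability}
For every $d\geq1$,
$$
H_j(X_d,X_{d-1})=0\quad\text{and}\quad\pi_j(X_d,X_{d-1})=0
\qquad\text{for }j<\frac{2d}{5}.
$$
Consequently $X_d\to X_\infty$ induces isomorphisms on $\pi_j$ and $H_j$ for $j<(2d-3)/5$.
On the other hand, $H_{8d}(X_d,X_{d-1})\neq0$.
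\end{theorem}

Our second result is local, and it holds on every threefold.
Let $Y$ be a smooth threefold embedded as a closed subvariety of a projective space.
For a nonzero effective $1$-cycle $Z$ on $Y$, set
$$
v(Z)=-K_Y\cdot Z-\deg(Z-Z_{\mathrm{red}}).
$$
When $Z$ is reduced, this is the expected dimension of the Chow variety at $Z$.

\begin{theorem}\label{thm:depth}
The cycle $Z$ has a neighbourhood $A$ in the Chow variety of $Y$ such that,
for every closed analytic subset $W\subset A$, the local cohomology sheaves satisfy
$$
\mathcal{H}^j_W(\ZZ_A)=0\qquad\text{for }j<\frac{v(Z)-\dim W}{5}.
$$
\end{theorem}

Without the denominator $5$, this is the vanishing enjoyed by the zero set of $c$ functions on a manifold of dimension $v(Z)+c$;
compare the rectified depth of Grothendieck and Hamm--L\^e~\cite{HammLe}.
We know no such presentation of the Chow variety.
The theorem nevertheless recovers a fixed fraction of its topological consequences.

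We state two corollaries, which are proved in Section~\ref{sec:proofs}.

\begin{corollary}\label{cor:betti}
For $0\leq j<(2d-3)/5$, the Betti number $b_j(X_d)$ is zero if $j$ is odd and equals $\lfloor j/4\rfloor+1$ if $j$ is even.
For $d\geq13$, the least odd $j$ with $b_j(X_d)\neq0$ satisfies
$$
\frac{2d-3}{5}\leq j\leq 8d-37 .
$$
\end{corollary}

\begin{corollary}\label{cor:lefschetz}
Let $X$ be a connected component of the Chow variety of curves on $Y$, and suppose that $v(Z)\geq v$ for all $Z\in X$.
If $W\subset X$ is the common zero set of $c$ sections of ample line bundles, then
$$
H_j(X,W)=0\qquad\text{for }j<\frac{v-c+1}{5}.
$$
If $-K_Y=\cO_Y(i)$ and the curves have degree $d$, one may take $v=(i-1)d+1$.
In particular, the space curves of degree $d$ that meet any $c\leq d$ given lines form a variety with the homology of $X_\infty$ in degrees below $(2d-3)/5$.
\end{corollary}

The constants are unlikely to be optimal.
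We neither prove nor disprove Lawson's range $2d$ for space curves,
and we make no assertion about the stability of Chow groups.

Both theorems are proved by parametrizing cycles by maps from smooth curves.
A pencil turns such a curve into a branched cover of $\PP^1$, locally equipped with two further functions.
The difficulty is that the genus can drop along a locus that need not be the support of a Cartier divisor, so Artin vanishing does not apply.
Near a singular point of multiplicity $\mu$, we lose at most $\mu-1$ degrees of vanishing.
On a threefold such a point costs at least $2\mu-3$ conditions, regardless of the genus.
A \v{C}ech resolution indexed by the singular points prevents the losses from accumulating when singularities collide.

Several ingredients have precedents.
The use of the ramification in one fibre to produce affine strata goes back to Diaz~\cite{Diaz} and Looijenga~\cite{Looijenga}.
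Hurwitz spaces with colliding branch points are studied by Deopurkar~\cite{Deopurkar} and Bianchi~\cite{Bianchi}.
Pardon~\cite{Pardon} exploits the fact that, on a threefold, curves of all genera can be treated together as cycles.
Our treatment of multiple curves is modelled on the contractibility of Ran spaces~\cite{BD,Bianchi}, although the proof is different.

Section~\ref{sec:depth} contains the sheaf-theoretic lemmas, and Section~\ref{sec:local} proves the main local estimate.
Sections~\ref{sec:maps} and~\ref{sec:multiple} transfer it to spaces of maps and then to cycles.
Section~\ref{sec:proofs} deduces the results stated above.

\section{Fractional depth of constructible complexes}\label{sec:depth}

Fix a field $\Lambda$.
A \emph{complex} on a reduced complex space is a bounded below complex of sheaves of $\Lambda$-vector spaces
whose cohomology sheaves are constructible for a single analytic Whitney stratification.
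For a locally closed subset $S$, let $i_S$ be its inclusion and put $K_S=i_{S!}i_S^*K$.
For real $t$, we write $K\in D^{\geq t}$ if the cohomology sheaves of $K$ vanish in degrees below $t$.
The symbols $\pD^{\geq j}$ and $\pH^j$ refer to the middle perversity.
A \emph{function} is a continuous $\CC$-valued map with analytic graph.
Replacing the space by this graph makes the function holomorphic and does not change the topology.

We use Artin's theorem in the following form.
The functor $Rf_!$ preserves $\pD^{\geq0}$ when $f$ is an affine morphism of varieties~\cite[Sec.~4.1]{BBD}.
The same holds for a holomorphic map under which small Stein open sets have Stein preimages,
provided the direct image is constructible~\cite[Sec.~10.3]{KS}.
In particular, if $P$ is perverse and $g$ is a function, then $P_{\{g\neq0\}}$ is perverse
and $P_{\{g=0\}}$ has perverse cohomology only in degrees $-1$ and $0$.

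For $0<\alpha\leq1$ and real $\gamma$, let $\cD_\alpha(\gamma)$ be the class of complexes $K$ such that
\begin{equation}\label{eq:depth}
i_S^!K\in D^{\geq\gamma-\alpha\dim S}\qquad\text{for every stratum }S.
\end{equation}
This condition is local and is unchanged by refining the stratification.
One has $\cD_1(n)=\pD^{\geq n}$.
The class $\cD_\alpha(\gamma)$ is closed under extensions, direct summands, finite direct images,
and derived invariants of a finite group acting trivially on the space.
The parameter $\gamma$ is additive under external products,
and it increases by $\alpha e$ under smooth pullback of relative dimension $e$.

\begin{lemma}\label{lem:perverse}
A complex $K$ belongs to $\cD_\alpha(\gamma)$ if and only if
\begin{equation}\label{eq:support}
j\geq\gamma+(1-\alpha)\dim\supp\pH^j(K)
\end{equation}
whenever $\pH^j(K)\neq0$.
\end{lemma}

\begin{proof}
Let $P$ be perverse with support of dimension $s$, and suppose that $j\geq\gamma+(1-\alpha)s$.
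For a stratum $S$ in the support, $i_S^!P[-j]$ begins in degree at least $j-\dim S\geq\gamma-\alpha\dim S$.
Hence~\eqref{eq:support} is sufficient.

Conversely, let $K\in\cD_\alpha(\gamma)$, and let $P=\pH^j(K)$ be its lowest nonzero perverse cohomology.
Consider the triangle $P[-j]\to K\to K'$, where $K'\in\pD^{\geq j+1}$.
Along a stratum $S\subset\supp P$ of maximal dimension $s$, the nonzero sheaf $H^{j-s}(i_S^!P[-j])$ injects into $H^{j-s}(i_S^!K)$.
Thus $j-s\geq\gamma-\alpha s$, which is~\eqref{eq:support}.
The complex $K'$ again satisfies~\eqref{eq:depth}.
Indeed, it agrees with $K$ outside $\supp P$, and on $\supp P$ the inequality of the first paragraph applies.
We conclude by induction on $j$.
\end{proof}

\begin{lemma}\label{lem:artin}
Let $K$ be a complex on $X$.
\begin{enumerate}
\item[(i)] If $K\in\cD_\alpha(\gamma)$ is algebraically constructible and $f$ is an affine morphism, then $Rf_!K\in\cD_\alpha(\gamma)$.
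In particular, $H^j_c(X,K)=0$ for $j<\gamma$ when $X$ is affine.
\item[(ii)] If $K\in\cD_\alpha(\gamma)$, its restriction to the common zero set of $c$ functions belongs to $\cD_\alpha(\gamma-\alpha c)$.
\item[(iii)] Let $U$ be the complement of the common zero set of $m$ functions, and assume $\alpha\leq1/m$.
If $K|_U\in\cD_\alpha(\gamma)$, then $K_U\in\cD_\alpha(\gamma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:perverse}, we may replace $K$, or $K|_U$ in (iii), by $P[-j]$.
Here $P$ is perverse, its support has dimension $s$, and $j\geq\gamma+(1-\alpha)s$.

In (i), the complex $Rf_!P$ lies in $\pD^{\geq0}$ and has support of dimension at most $s$.

In (ii), it suffices to treat one function $g$.
The sheaf $\pH^0(P_{\{g=0\}})$ has support of dimension at most $s$.
The sheaf $\pH^{-1}(P_{\{g=0\}})$ is the kernel of $P_{\{g\neq0\}}\to P$, so its support has dimension at most $s-1$.
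Both satisfy~\eqref{eq:support} with $\gamma-\alpha$ in place of $\gamma$, after the shift by $j$.

In (iii), let $S$ be a stratum outside $U$ in the closure of $\supp P$, and write $\dim S=s-N$ with $N\geq1$.
Filtering $U$ by the sets $\{g_1=\cdots=g_k=0\neq g_{k+1}\}$ gives $P_U\in\pD^{\geq1-m}$.
Moreover, the local cohomology of $P_U$ along $X\setminus U$ is the restriction of $Ri_{U*}P[-1]$, which lies in $D^{\geq1-s}$.
Therefore $i_S^!P_U[-j]$ begins in degree at least
$$
j-s+\max(1,N-m+1)\geq\gamma-\alpha s+N/m\geq\gamma-\alpha\dim S.
$$
This proves (iii).
\end{proof}

\section{Degenerating covers with two functions}\label{sec:local}

\subsection{Clusters}

Let $C$ be a disc or $\PP^1$, with coordinate $x$ and a base point $x_*$.
We consider branched covers $x:\Sigma\to C$ of degree $d$, where $\Sigma$ is smooth and possibly disconnected.
They are required to be unramified over $x_*$, and the sheets over $x_*$ are labelled.
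The covers with $b$ simple branch points form a finite unramified cover of a configuration space.
Let $B$ be the normalization of $\Sym^b(C\setminus x_*)$ in this cover.
For $h\in B$, we write $\Br(h)$ both for the corresponding divisor and for its monic polynomial in a local coordinate.

A point $h$ is a local branch of the space of simple covers.
It therefore determines an unramified cover of $C\setminus\Br(h)$, whose smooth completion we call $\Sigma_h$.
Take small discs around the points of $\Br(h)$ and a simple cover close to $h$.
A connected component of this cover above one of the discs is a \emph{cluster} of $h$.
Suppose that a cluster $c$ has degree $m$, genus $g$, $\nu$ boundary circles, and $b_c$ branch points.
Put $\delta=\delta(c)=g+\nu-1$.
Its Euler characteristic is $\nu-2\delta$, and Riemann--Hurwitz gives
\begin{equation}\label{eq:RH}
b_c=m-\nu+2\delta .
\end{equation}
In $\Sigma_h$ the cluster is replaced by $\nu$ discs, with centres $p_1,\ldots,p_\nu$.
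We call $c$ \emph{singular} if $\delta>0$, and \emph{big} if it is singular and $m\geq3$.

Cutting along the boundary circles gives an isomorphism of germs
\begin{equation}\label{eq:product}
(B,h)\cong\prod_c(B_c,h_c),
\end{equation}
where $B_c$ is a space of connected covers of a disc and $h_c$ has the single cluster $c$.
Indeed, both sides are normal, are finite over the symmetric product, and agree on the locus of simple covers.
If $c$ is not singular, then $B_c$ is the space of polynomials $u^m+t_2u^{m-2}+\cdots+t_m$.
Hence the set $B^\circ$ of points without singular clusters is the usual smooth Hurwitz space of covers whose branch divisor has degree $b$.

Let $\cC\to B\times C$ be the normal finite cover that extends the unramified cover of $\{\Br\neq0\}$.
Its fibre over $h$ is obtained topologically from $\Sigma_h$ by identifying $p_1,\ldots,p_\nu$ for each cluster.
We thus regard clusters as points of $\cC$.
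The singular clusters form a closed analytic subset of $\cC$, finite over $B$, and so do the big clusters.
To see this, note that the type of a cluster is locally constant along the strata defined by the multiplicities of $\Br$,
and that a limit of singular, respectively big, clusters is again singular, respectively big.

\subsection{The local models}

Let $\cR$ be the direct image of $\cO_{\cC}$ on $B\times C$.
It is coherent, and it is locally free both over $B^\circ$ and where $\Br\neq0$.
After shrinking $B$ around a given point, choose vector bundles
$$
\cF\subset\cR\subset\cF^+
$$
that agree outside a divisor finite over $B$.
They can be constructed as follows.
Near a branch point $x_0$ of $h$, take $d$ sections of $\cR$ that form a basis at $(h,x)$ for $x\neq x_0$ close to $x_0$,
and let $\cF$ be their span.
Some Weierstrass polynomial $\Delta\in\cO_B[x]$ annihilates $\cR/\cF$, and we put $\cF^+=\Delta^{-1}\cF$.
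Away from these neighbourhoods we take both bundles equal to $\cR$.

The direct image $E$ of $\cF^+/\cF$ is a vector bundle on $B$.
Over $B^\circ$ it contains the subbundle $V$ with fibres $V_h=\cR_h/\cF_h$.
For $r\in\{1,2\}$, consider the total spaces and the sheaf
$$
M=V^{\oplus r}\subset E^{\oplus r},\qquad K=\Lambda_M,\qquad n=\dim M=b+r\rk V.
$$
The manifold $M$ is Zariski open in its closure $\Mb$, which is analytic because $V$ is the image of a holomorphic matrix defined on $B$.

\begin{proposition}\label{prop:local}
\leavevmode
\begin{enumerate}
\item[(i)] If $\alpha\leq1/d$, then $K\in\cD_\alpha(\alpha n)$.
\item[(ii)] Let $r=2$, and choose a stratification adapted to $K$ such that the number $a(S)$ of big clusters is constant on each stratum $S$.
Then
\begin{equation}\label{eq:local}
i_S^!K\in D^{\geq(n-\dim S)/5+a(S)}.
\end{equation}
In particular, $K\in\cD_{1/5}(n/5)$.
\end{enumerate}
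\end{proposition}

The constant in (ii) does not depend on $d$ or $b$.
The term $a(S)$ is included for the sake of the induction.

Enlarging $\cF^+$ changes $E^{\oplus r}$ by a closed embedding, and shrinking $\cF$ replaces $K$ by its pullback to a vector bundle.
Any two choices have a common refinement, so the proposition does not depend on them.
Choosing $\cF$ and $\cF^+$ as direct sums over the clusters, we see from~\eqref{eq:product} that locally, up to these two operations,
\begin{equation}\label{eq:factor}
K\cong\mathop{\boxtimes}_c K_c .
\end{equation}
Both assertions of the proposition are compatible with external products.

If $c$ is not singular, then $K_c$ is the constant sheaf on a closed submanifold.
If $c$ has degree two, then $B_c^\circ$ is the complement of the discriminant of $\Br$.
Consequently
\begin{equation}\label{eq:small}
K\in\pD^{\geq n}\quad\text{on the open set where there is no big cluster.}
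\end{equation}
The proposition holds on this open set.

We prove it in general by induction on $b$.
By~\eqref{eq:factor} and~\eqref{eq:small}, we may assume that $C$ is a disc
and that we work near a point of $B$ with a single cluster, which is big.
Let $m,\nu,\delta$ be its invariants.
Let $\Gamma\subset B$ be the curve on which all $b$ branch points coincide.
Every point of $\Gamma$ has a single cluster with these invariants.
Outside $\Gamma$ every cluster has fewer than $b$ branch points,
so \emph{the proposition holds over $B\setminus\Gamma$} by induction.

\begin{proof}[Proof of Proposition~\ref{prop:local}(i)]
Expand $\Br(h)$ about the barycentre of its roots.
Since $\delta>0$, we have $b=m+\nu+2g-2\geq m$, so the first $m$ coefficients vanish on $\Gamma$.
They have no common zero on $B^\circ$, because a smooth cover of degree $m$ has branch multiplicity at most $m-1$ at each point.
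Let $U$ be the complement of their common zero set.
Then $K=K_U$, and Lemma~\ref{lem:artin}(iii) applies.
\end{proof}

\subsection{Multiplicity and codimension}

For the rest of this section $r=2$.
We arrange that $\cF\subset\Br\cdot\cR$ and $\cF^+=\Delta^{-1}\cF$.
In a basis $s_1,\ldots,s_m$ of $\cF$, we represent an element of $E$ by
$\Delta^{-1}\sum w_i(x)s_i$, where the $w_i$ are polynomials of degree less than $\deg\Delta$.
A point of $E^{\oplus2}$ is then a triple $(h,y,z)$, with $y$ and $z$ meromorphic on $\Sigma_h$.
On $M$ they are holomorphic.

\begin{lemma}\label{lem:continuity}
At every point of $\Mb$, both $y$ and $z$ are holomorphic on $\Sigma_h$.
They define functions on $\Mb\times_B\cC$.
In particular, they take a single value on each cluster.
\end{lemma}

\begin{proof}
Let points of $M$ converge to $(h,y,z)$.
The corresponding functions $y'$ converge to $y$ away from the zeros of $\Delta$,
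and the maximum principle bounds them near these zeros.
Hence $y$ is holomorphic.

Now take a small connected piece of the nearby cover around a point of the fibre $\cC_h$.
The function $y'$ maps its boundary into small discs around the values $y(p_i)$.
By the open mapping theorem, the whole piece maps into the union of these discs.
Since the piece is connected, the values $y(p_i)$ coincide and $y'$ is uniformly close to their common value.
This proves continuity.
The graph is analytic because $\Delta y$ is holomorphic.
The same argument applies to $z$.
\end{proof}

Fix a stratum $S\subset\Mb$ lying over $\Gamma$, and put $N=n-\dim S$.
We must prove that
\begin{equation}\label{eq:goal}
i_S^!K\in D^{\geq N/5+1}.
\end{equation}
At a point of $S$ with cluster $c$, let $\mu_i$ be the least order of vanishing at $p_i$ among $x-x(c)$, $y-y(c)$ and $z-z(c)$.
The sum $\mu=\sum\mu_i$ is the multiplicity of the limit cycle in $\CC^3$.
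Choose a point $P\in S$ at which $\mu$ is least, and let $\mu$ denote this value from now on.

\begin{lemma}\label{lem:codim}
One has $N\geq m-\nu+2\mu-3$.
If $N=\mu=3$, then $K\in\pD^{\geq n}$.
\end{lemma}

\begin{proof}
The number of zeros of the discriminant of the basis $s_1,\ldots,s_m$ is independent of $h$.
For $h\in B^\circ$ it is $b+2\rk V$.
For $h\in\Gamma$ it is $m-\nu+2\dim\cO(\Sigma_h)/\cF_h$.
By~\eqref{eq:RH},
$$
\dim\cO(\Sigma_h)/\cF_h=\rk V+\delta\qquad(h\in\Gamma).
$$
At a point of $S$, let $I\subset\cO(\Sigma_h)$ be the ideal of functions vanishing to order $\mu_i$ at each $p_i$.
It contains $\cF_h$, its colength is at least $\mu$, and $y,z\in\CC+I$.
For given $h$ there are finitely many possibilities for $I$.
Hence
\begin{equation}\label{eq:dimS}
\dim S\leq1+2(\rk V+\delta-\mu+1).
\end{equation}
Since $n=m-\nu+2\delta+2\rk V$, the first assertion follows.

Suppose that $N=\mu=3$.
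Then $m=\nu$, and $\nu\leq\mu=3\leq m$ gives $m=\nu=3$.
Equality holds in~\eqref{eq:dimS}, so some fibre of $S\to\Gamma$ contains an open subset of $((\CC+I)/\cF_h)^{\oplus2}$, with all $\mu_i=1$.
Elements of $\cF_h$ vanish to order at least $b\geq2$ at each $p_i$, so the linear terms of $y$ and $z$ on the three sheets can be chosen generally.
The discriminant of the triple $(1,y,z)$ then has a zero of order four at $x(c)$.
On $M$ this discriminant is divisible by $\Br$.
Thus $b\leq4$, and~\eqref{eq:RH} forces $b=4$ and $g=0$.

Our covers are trivial near the boundary of the disc.
They therefore extend to rational functions with three labelled simple poles,
$$
x=t_0+t_1u+\frac{t_2}{u}+\frac{t_3}{u-1},\qquad(t_0,t_1,t_2,t_3)\in\CC\times(\CC^*)^3 .
$$
It follows that $B^\circ$ meets small Stein open subsets of $B$ in Stein sets.
The same is then true of $M\subset E^{\oplus2}$, and Artin's theorem gives $K\in\pD^{\geq n}$.
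\end{proof}

\begin{remark}
The genus drop $\delta$ cancels in this computation because there are exactly two functions.
With a third function, the bound for $N$ would contain the term $-\delta$.
This is the place where the ambient dimension is used.
\end{remark}

\subsection{Critical values of a general projection}

Choose an affine linear form $\lambda$ in $x,y,z$ which, at $P$, vanishes to order exactly $\mu_i$ at each $p_i$.
Replace the disc by a smaller one around $x(c)$, over whose closure $\lambda$ and $d\lambda$ have no other zeros.
Replace $\Mb$ by a small neighbourhood of $P$.
For $Q=(h,y,z)\in\Mb$, define
$$
R_Q(T)=\prod_{p\in\Sigma_h}(T-\lambda(p))^{\ord_pd\lambda}\prod_{c'}(T-\lambda(c'))^{2\delta(c')},
$$
where $c'$ runs over the clusters of $h$.
All roots of $R_Q$ lie in a fixed small disc around $0$, over which $\lambda:\Sigma_h\to\CC$ is a branched cover of degree $\mu$.

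Let $t(Q)$ be the mean value of $\lambda$ on the fibre of $x$ over the barycentre of $\Br(h)$.
This is a function on $\Mb$.
If $h\in\Gamma$, it is the value of $\lambda$ at the unique cluster.
Set
\begin{align*}
U&=\{Q\in\Mb:\lambda(c')\neq t(Q)\text{ for every singular cluster }c'\},\\
W_k&=\{Q\in\Mb:\ord_{t(Q)}R_Q=k\}.
\end{align*}
The set $U$ is open, contains $M$, and has no point over $\Gamma$.
Since $\lambda$ has degree $\mu$, it is contained in $W_0\cup\cdots\cup W_{\mu-1}$.

\begin{lemma}\label{lem:critical}
The coefficients of $R_Q$ are functions on $\Mb$, and $U\cap W_k$ is open and closed in $W_k$.
Moreover $\mu\geq2$, and if $\mu=2$ then $K\in\pD^{\geq n}$ near $P$.
\end{lemma}

\begin{proof}
Let points of $M$ converge to $Q$.
On a small piece of the cover around a point $c'\in\cC_h$, the number of zeros of $d\lambda$
is determined by the boundary winding numbers and the Euler characteristic.
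The latter is $\nu(c')-2\delta(c')$ on the nearby cover and $\nu(c')$ on $\Sigma_h$.
The nearby piece therefore carries $2\delta(c')$ additional zeros.
By Lemma~\ref{lem:continuity}, all its critical values tend to $\lambda(c')$.
Thus $R_Q$ is continuous on $\Mb$.
It is holomorphic on $M$, so its coefficients have analytic graphs.

For $Q\in W_k$, take a circle around $t(Q)$ that encloses no other root of $R_Q$ and passes through none.
The same circle serves for nearby points of $W_k$.
The cover $\lambda$ is unramified over it, with a locally constant number $\nu'$ of components.
This number is also the cardinality of $\lambda^{-1}(t(Q))\subset\Sigma_h$.
Therefore
$$
k=\mu-\nu'+2\sum_{\lambda(c')=t(Q)}\delta(c').
$$
The last sum is locally constant on $W_k$, and it vanishes exactly on $U\cap W_k$.

If $\mu=1$, then $R_Q=1$ on $M$, whereas $R_P\neq1$.
If $\mu=2$, then $R_Q$ has simple roots on $M$ and a multiple root at every point of $\Mb\setminus M$.
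In that case $M$ is the complement of the zero set of a single function, and the last assertion follows.
\end{proof}

\subsection{Marked clusters}

\begin{proof}[Proof of Proposition~\ref{prop:local}(ii)]
If $\mu=2$, then $\nu\leq2<m$, so Lemma~\ref{lem:codim} gives $N\geq2$.
In this case, and also when $N=\mu=3$, we have $i_S^!K\in D^{\geq N}$, which implies~\eqref{eq:goal}.
In all remaining cases $N\geq4$, and the inequality $\mu\leq(N+3)/2$ between integers gives
\begin{equation}\label{eq:numerics}
N-\mu+1\geq N/5+1.
\end{equation}

Let $\Xi\subset\Mb$ be the closed set of points having a big cluster, and let $\iota$ be the inclusion of its complement.
Put $G=R\iota_*\iota^*K$.
Since $K=K_U$, there is a triangle
\begin{equation}\label{eq:triangle}
(R\Gamma_\Xi K)_U\longrightarrow K\longrightarrow G_U .
\end{equation}
We estimate its outer terms near $P$.

By~\eqref{eq:small} and the left exactness of $R\iota_*$, we have $G\in\pD^{\geq n}$.
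The set $W_k$ is defined by the vanishing of $k$ functions and the nonvanishing of one more.
Hence $G_{W_k}\in\pD^{\geq n-k}$.
By Lemma~\ref{lem:critical}, $G_{U\cap W_k}$ is a direct summand of $G_{W_k}$.
As $k\leq\mu-1$ on $U$, we obtain
\begin{equation}\label{eq:good}
G_U\in\pD^{\geq n-\mu+1}.
\end{equation}

For $a\geq1$, let $\rho_a:\Xi_a\to\Mb$ be the finite map whose fibre over $Q$ consists of the unordered $a$-tuples of big clusters of $Q$, repetitions allowed.
Let $L_a$ be the sign local system on the locus of distinct clusters, extended by zero to $\Xi_a$.
The alternating \v{C}ech complex of the finite surjection $\Xi_1\to\Xi$ is a finite resolution
$$
0\longrightarrow\Lambda_\Xi\longrightarrow\rho_{1*}L_1\longrightarrow\rho_{2*}L_2\longrightarrow\cdots .
$$
Indeed, its stalk at a point of $\Xi$ is the augmented cochain complex of a simplex.
Consequently $R\Gamma_\Xi K=R\mathcal{H}om(\Lambda_\Xi,K)$ is an iterated extension of the complexes
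$$
\rho_{a*}K_a[a-1],\qquad K_a=R\mathcal{H}om(L_a,\rho_a^!K).
$$
Consider on $\Xi_a$ the function
$$
g_a(Q,c_1,\ldots,c_a)=\prod_{i=1}^a\bigl(\lambda(c_i)-t(Q)\bigr).
$$
The open set $\{g_a\neq0\}$ contains $\rho_a^{-1}U$ and has no point over $\Gamma$.
We need two facts about $K_a$ on this set.

First, it belongs to $\cD_{1/5}(n/5+a)$ there.
Let $S'$ be a stratum of this set that maps by a local isomorphism to a stratum $S''$ of $\Mb$.
Then
$$
i_{S'}^!K_a=(L_a|_{S'})^\vee\otimes\rho_a^*\,i_{S''}^!K.
$$
This vanishes unless the $a$ marked clusters are distinct.
If they are distinct, then $a(S'')\geq a$, and the inductive estimate~\eqref{eq:local} applies.

Second, the stalks of $K_a$ vanish on $\{g_a\neq0\}\setminus\rho_a^{-1}U$.
At such a point there is a singular cluster $c_0$ with $\lambda(c_0)=t(Q)$, and $c_0$ is not marked.
The space $\Xi_a$ and the sheaf $L_a$ are pulled back from a space finite over $B$.
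Near our point they involve only the factors of~\eqref{eq:product} belonging to the marked clusters.
By~\eqref{eq:factor}, $K_a$ is therefore locally an external product with $K_{c_0}$ as one factor.
Since $c_0$ is singular, this factor has zero stalk.

The second fact gives $(\rho_{a*}K_a)_U=\rho_{a*}\bigl((K_a)_{\{g_a\neq0\}}\bigr)$.
By the first fact and Lemma~\ref{lem:artin}(iii), applied to the single function $g_a$, this complex belongs to $\cD_{1/5}(n/5+a)$.
After the shift by $a-1$ we find
\begin{equation}\label{eq:marked}
(R\Gamma_\Xi K)_U\in\cD_{1/5}(n/5+1).
\end{equation}

Apply $i_S^!$ to~\eqref{eq:triangle} at a general point of $S$ near $P$.
By~\eqref{eq:marked} and~\eqref{eq:good}, the outer terms begin in degrees at least $N/5+1$ and $N-\mu+1$.
Inequality~\eqref{eq:numerics} now proves~\eqref{eq:goal} and completes the induction.
\end{proof}

\section{Maps from smooth curves}\label{sec:maps}

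In this section and the next, $x:Y^\circ\to\PP^1$ is a smooth morphism of relative dimension $r$,
and $A$ is a variety of complete effective $1$-cycles on $Y^\circ$ of degree $d$ over $\PP^1$.
We need two cases.

\smallskip
\noindent\emph{The threefold case} ($r=2$, $\alpha=1/5$).
The variety $Y^\circ$ is obtained from $Y$ by removing the base locus and the critical points of a pencil of hyperplanes.
The variety $A$ consists of all cycles $Z$ contained in $Y^\circ$ with given degree $d$ and given $\kappa=-K_Y\cdot Z$.

\smallskip
\noindent\emph{The surface case} ($r=1$, $\alpha=1/d$).
The variety $Y^\circ$ is the total space of $\cO_{\PP^1}(q)$ with $q\geq1$.
Here $A=\bigoplus_{i=1}^dH^0(\PP^1,\cO(iq))$ is the affine space of monic equations, and $\kappa=(q+2)d$.

\smallskip
Let $\cM_b$ be the Deligne--Mumford stack of maps $f:\Sigma\to Y^\circ$ from smooth projective curves, possibly disconnected,
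such that $x\circ f$ is finite with branch divisor of degree $b$ and $f_*[\Sigma]\in A$.
Multiple covers are allowed.
The expected dimension of $\cM_b$ is
\begin{equation}\label{eq:vdim}
v_b=b+\chi(\Sigma,f^*T_{Y^\circ/\PP^1})=
\begin{cases}
\kappa,&r=2,\\
(q+1)d+b/2,&r=1.
\end{cases}
\end{equation}
Let $\varphi:\cM_b\to A\times\PP^b$ send a map to its cycle and its branch divisor,
and let $\mathcal{Q}_b$ be the compactly supported derived direct image of $\Lambda$ under $\cM_b\to A$.
Cohomology of a quotient stack always means equivariant cohomology.

\begin{proposition}\label{prop:maps}
One has $R\varphi_!\Lambda\in\cD_\alpha(\alpha v_b)$.
\end{proposition}

\begin{proof}
The assertion is local, so we fix $x_*\in\PP^1$ and consider only branch divisors that avoid it.
Then $\cM_b=[\cN/\mathfrak{S}_d]$, where $\cN$ is the space of maps with labelled sheets over $x_*$.
Since $\cD_\alpha(\gamma)$ is closed under derived invariants, it suffices to treat $\cN$.

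Consider the pairs $(h,f)$, where $h\in B$ and $f:\Sigma_h\to Y^\circ$ is a map over $\PP^1$ with cycle in $A$.
Give them the topology of uniform convergence away from $\Br(h)$, and let $\overline{\cN}$ be the closure of $\cN$.
The map
$$
\overline{\cN}\longrightarrow A\times\Sym^b(\PP^1\setminus x_*)
$$
is continuous and has finite fibres.
It is also proper.
Indeed, suppose that the cycles converge to $Z$ and the branch divisors converge.
A subsequence converges in $B$.
Away from the limit divisor, the maps are local sections of $x$ staying close to $Z$, so a further subsequence converges by Montel's theorem.
The limit takes values in $Z$ and hence extends over $\Sigma_h$.
Each cluster is connected and maps close to a finite fibre of $Z$, so the limit sends it to a single point.

It remains to show that near a point $(h,f)$ the space $\overline{\cN}$ is analytic and $\Lambda_{\cN}\in\cD_\alpha(\alpha v_b)$.
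The finite map above is holomorphic on $\cN$, so it will have analytic graph, and the proposition will follow.

Choose small concentric discs $D'\Subset D$ around each point of $\Br(h)$, or around an arbitrary point if $b=0$.
Choose $\cF$ and $\cF^+$ with $\cF^+/\cF$ supported in the discs $D'$.
Around the image of each cluster, take coordinates $(x,w)$ on $Y^\circ$ with $w\in\CC^r$.
Over the complement of the closed discs $\overline{D'}$, all nearby covers are identified with one open Riemann surface $\Sigma'$.
The graph of $f$ over $\Sigma'$ is Stein and has a fibrewise tubular neighbourhood~\cite[Sec.~3.3]{Forstneric}.
Maps $\Sigma'\to Y^\circ$ over $\PP^1$ close to $f$ are therefore given by small bounded holomorphic maps $u':\Sigma'\to\CC^r$.

A bounded section of $(\cF^+)^{\oplus r}$ over the discs $D$ can be written as a pair $(e,u)$,
where $e\in E^{\oplus r}$ and $u$ is a bounded section of $\cF^{\oplus r}$.
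The coordinates $w$ of $f$ form such a section, since they are limits of such sections.
Agreement of $(e,u)$ with $u'$ over the annuli $D\setminus\overline{D'}$ is a holomorphic equation
$$
\Phi(e,u,u')=0
$$
between Banach spaces, with the finite-dimensional parameter $e$.
To allow for the singularities of $B$, embed $B$ locally in a polydisc and extend to it the finitely many holomorphic functions on the annuli that enter $\Phi$.
The derivative of $\Phi$ in $(u,u')$ is the \v{C}ech differential of the vector bundle $\cG$ on $\PP^1$
obtained from $x_*f^*T_{Y^\circ/\PP^1}$ by substituting $\cF_h^{\oplus r}$ over the discs.
It is Fredholm, with kernel $H^0(\cG)$ and cokernel $H^1(\cG)$.
By the implicit function theorem, the solutions form the zero set of $h^1(\cG)$ holomorphic functions on an open subset of $E^{\oplus r}\times H^0(\cG)$.

The points of $\cN$ near $(h,f)$ are exactly the solutions with $e\in M$.
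For such a solution, the maximum principle ensures that $w$ remains in the coordinate chart.
Thus $\Lambda_{\cN}$ is the restriction of $K\boxtimes\Lambda_{H^0(\cG)}$ to this zero set.
Proposition~\ref{prop:local} and Lemma~\ref{lem:artin}(ii) give
$$
\Lambda_{\cN}\in\cD_\alpha\bigl(\alpha(n+\chi(\cG))\bigr).
$$
The index $\chi(\cG)$ can be computed at a nearby point of $\cN$, where $\cG$ has colength $r\rk V$ in $x_*f^*T_{Y^\circ/\PP^1}$.
Hence $n+\chi(\cG)=v_b$.
\end{proof}

The divisors of multiplicity exactly $k$ at $\infty$ form an affine space $\Aff^{b-k}\subset\PP^b$, locally defined by $k$ equations.
Parts (i) and (ii) of Lemma~\ref{lem:artin} therefore give the following.

\begin{corollary}\label{cor:maps}
Suppose that, over an open subset of $A$, every map in $\cM_b$ has branch multiplicity at most $e$ at $\infty$.
Then $\mathcal{Q}_b\in\cD_\alpha(\alpha(v_b-e))$ on this subset.
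One may always take $e=d-1$.
\end{corollary}

\section{Cycles with multiple components}\label{sec:multiple}

A reduced cycle has a unique parametrization by a smooth curve, but a multiple curve has parametrizations of unbounded genus.
We show that, when all genera are glued together, these parametrizations form an acyclic space in any prescribed range.

Fix a Hermitian norm on $H^0(\PP^1,\cO(b))$.
Let $\cS_b$ parametrize the pairs $(f,\sigma)$, where $f\in\cM_{b'}$ for some $b'\leq b$,
and $\sigma$ is a section of $\cO(b)$ of norm one whose divisor contains the branch divisor of $x\circ f$.
A sequence converges if the sections $\sigma$ converge and,
outside arbitrarily small discs around the zeros of the limit section,
the covers are eventually constant and the maps converge uniformly.
More precisely, on the subset $\sigma(x_*)\neq0$ we label the sheets over $x_*$ and use this rule to define a locally compact Hausdorff space with an action of $\mathfrak{S}_d$.
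The quotient stacks for different $x_*$ glue to a topological stack $\cS_b$ with finite stabilizers.

The cycle map $\pi:\cS_b\to A$ is proper.
Outside a given finite set of discs there are only finitely many unramified covers of degree $d$,
and Montel's theorem applies as in the proof of Proposition~\ref{prop:maps}.
The branch multiplicity of the limit cover at a point is at most the number of branch points that converge to it,
so the condition on $\sigma$ persists.

For the same reason, the subsets where $b'$ is at most a given number are closed.
If $b'$ does not drop in the limit, then no singular cluster appears, by~\eqref{eq:RH}.
Hence the locus with a fixed $b'$ is the unit sphere bundle of a complex vector bundle of rank $b-b'+1$ on $\cM_{b'}$.
It follows that
\begin{equation}\label{eq:filtration}
R\pi_*\Lambda\ \text{ is an iterated extension of the }\ \mathcal{Q}_{b'}\ \text{ and }\ \mathcal{Q}_{b'}[-2(b-b')-1],\qquad b'\leq b.
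\end{equation}
In particular, it is constructible.

\begin{proposition}\label{prop:acyclic}
For every $k\geq1$ and all sufficiently large $b$, the cone of $\Lambda_A\to R\pi_*\Lambda$ lies in $D^{\geq k}$.
\end{proposition}

\begin{proof}
By proper base change, the assertion says that every fibre of $\pi$ has the cohomology of a point in degrees below $k$.

We first treat the surface case with $q\geq d(k+1)$.
Let $J$ be the cone.
It suffices to show that $i_S^!J\in D^{\geq k}$ for every stratum $S$.
Over a reduced curve, the fibre of $\pi$ is a sphere of dimension $2(b-b')+1$, where $b'\leq qd(d-1)$.
Thus $J\in D^{\geq k}$ on the open set of reduced curves when $b$ is large.

Let $S$ be a stratum of nonreduced curves.
We may assume that the degree $d'<d$ of the support, and the branch number $b''$ of its normalization, are constant on $S$.
At a general point of an equigeneric family of reduced curves on a surface,
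the tangent space injects into the sections of the normal sheaf of the normalization modulo torsion~\cite[Sec.~3.B]{HarrisMorrison}.
On a component of genus $g_i$ and degree $d_i$, this is a line bundle of degree at most $2g_i-2+(q+2)d_i$.
It has at most $g_i-1+(q+2)d_i$ independent sections.
Summing over the components gives
$$
\dim S\leq(q+1)d'+b''/2 .
$$
Suppose that $S$ lies in the closure of the image of $\cM_{b'}$.
By properness, the normalization of the support is then covered by a curve with at most $b'$ branch points over $\PP^1$, so $b''\leq b'$.
Formula~\eqref{eq:vdim} gives
\begin{equation}\label{eq:gap}
v_{b'}-\dim S\geq q+1 .
\end{equation}
By Corollary~\ref{cor:maps}, each $i_S^!\mathcal{Q}_{b'}$ begins in degree at least $(q+2-d)/d\geq k$.
By~\eqref{eq:filtration}, so does $i_S^!R\pi_*\Lambda$.
The variety $A$ is smooth of dimension $v_{b'}$ for $b'=qd(d-1)$,
so~\eqref{eq:gap} also gives $i_S^!\Lambda_A\in D^{\geq2q+2}$.
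Hence $i_S^!J\in D^{\geq k}$.

Now let $A$ be arbitrary, and let $Z=\sum m_iC_i\in A$.
A map with cycle $Z$ is the same as a cover of degree $m_i$ of each normalization $\widetilde C_i$.
The fibre $\pi^{-1}(Z)$ therefore depends only on the covers $\widetilde C_i\to\PP^1$ and the integers $m_i$.
The genera of the $\widetilde C_i$ are bounded on $A$.
So there is one integer $q\geq d(k+1)$ such that, for every $Z$,
some section of $x^*\cO(q)$ on $\coprod\widetilde C_i$ separates the points of a general fibre.
This section maps the $\widetilde C_i$ birationally onto distinct curves $C_i'$ in the total space of $\cO(q)$.
The fibre over $Z$ is then isomorphic to the fibre over $\sum m_iC_i'$, which has been treated.
\end{proof}

\section{Lefschetz and stability theorems}\label{sec:proofs}

All the integral groups below are finitely generated.
It is therefore enough to prove each vanishing statement with coefficients in an arbitrary field $\Lambda$.

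\subsection{Local cohomology and hyperplane sections}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
The base locus and the critical points of a general pencil of hyperplanes avoid $Z$.
We are thus in the threefold case of Section~\ref{sec:maps}.
Choose $\infty\in\PP^1$ so that its fibre meets $Z_{\mathrm{red}}$ transversally.
Every nearby cycle meets this fibre in at least $\deg Z_{\mathrm{red}}$ distinct points.
Each parametrization of such a cycle has branch multiplicity at most $\deg(Z-Z_{\mathrm{red}})$ at $\infty$.

By Corollary~\ref{cor:maps}, all the $\mathcal{Q}_{b'}$ belong to $\cD_{1/5}(v(Z)/5)$ on one neighbourhood of $Z$.
By~\eqref{eq:filtration}, so does $R\pi_*\Lambda$.
Proposition~\ref{prop:acyclic}, with $k>v(Z)$, now gives
\begin{equation}\label{eq:chow-depth}
\Lambda_A\in\cD_{1/5}(v(Z)/5)
\end{equation}
on this neighbourhood.
Choose a stratification for which $W$ is a union of strata.
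Each of these strata $S$ satisfies $i_S^!\Lambda_A\in D^{\geq(v(Z)-\dim W)/5}$, so $i_W^!\Lambda_A$ satisfies the same bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lefschetz}]
By~\eqref{eq:chow-depth}, $\Lambda_X\in\cD_{1/5}(v/5)$.
Let $\sigma_1,\ldots,\sigma_c$ be the sections.
Then $X\setminus W$ is filtered by the affine varieties $\{\sigma_1=\cdots=\sigma_k=0\neq\sigma_{k+1}\}$ with $0\leq k<c$.
Lemma~\ref{lem:artin} shows that $H^j(X,W;\Lambda)=H^j_c(X\setminus W,\Lambda)$ vanishes for $j<(v-c+1)/5$.

If $-K_Y=\cO_Y(i)$, then $v(Z)=(i-1)d+\deg Z_{\mathrm{red}}$.
Meeting a given line in $\PP^3$ is a hyperplane condition in the Chow embedding.
The last assertion follows by taking $v=3d+1$ and applying Theorem~\ref{thm:stability}, which we prove next.
\end{proof}

\subsection{Stability for space curves}

Let $\ell$ be the line used for stabilization, and let $H$ be a plane containing it.
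Let $T_d\subset X_d$ be the open set of cycles with no component in $H$.

\begin{proposition}\label{prop:T}
One has $H^j_c(T_d,\Lambda)=0$ for $j<2d/5$.
\end{proposition}

\begin{proof}
Intersection with $H$ is a continuous map $T_d\to\Sym^dH$.
By the Leray spectral sequence with compact supports, it suffices to prove the same vanishing for each fibre $F_\zeta$, where $\zeta\in\Sym^dH$.

Choose a line $\ell'\subset H$ that avoids $\zeta$.
Let $Y^\circ=\PP^3\setminus\ell'$, and let $x$ be the projection from $\ell'$, with $x^{-1}(\infty)=H\setminus\ell'=\Aff^2$.
The variety $A$ of cycles missing $\ell'$ is affine, and $F_\zeta$ is a fibre of the morphism $A\to\Sym^d\Aff^2$.
Here $v_b=4d$ for all $b$.

Fix $b$ and $0\leq k\leq d-1$, and restrict $R\varphi_!\Lambda$ to $A\times\Aff^{b-k}$.
A cover with branch multiplicity $k$ at $\infty$ has $d-k$ points over $\infty$.
The restricted complex is therefore supported over the closed subvariety of $\Sym^d\Aff^2$ consisting of the zero-cycles with at most $d-k$ distinct points.
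This affine variety has dimension $2(d-k)$.
Hence there are $2(d-k)$ regular functions vanishing at $\zeta$ that have only finitely many common zeros on it.
By Proposition~\ref{prop:maps} and Lemma~\ref{lem:artin}(ii),
the restriction of $R\varphi_!\Lambda$ to $F_\zeta\times\Aff^{b-k}$ is a direct summand of a complex in
$$
\cD_{1/5}\Bigl(\frac{4d-k-2(d-k)}{5}\Bigr)\subset\cD_{1/5}\Bigl(\frac{2d}{5}\Bigr).
$$
Lemma~\ref{lem:artin}(i) gives $H^j_c(F_\zeta,\mathcal{Q}_b)=0$ for $j<2d/5$ and every $b$.
Restricting~\eqref{eq:filtration} and Proposition~\ref{prop:acyclic} to $F_\zeta$, we obtain the same vanishing for $H^j_c(F_\zeta,\Lambda)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
The complement of $X_{d-1}$ in $X_d$ consists of the cycles that do not contain $\ell$.
Stratify it by the degree $e$ of the part lying in $H$.
Since addition of cycles is proper, the $e$-th stratum is homeomorphic to $T_{d-e}\times G_e$,
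where $G_e$ is the variety of curves of degree $e$ in $H$ that do not contain $\ell$.
Restriction of equations to $\ell$ makes $G_e$ an affine space bundle of rank $e(e+1)/2$ over $\PP^e$.
By Proposition~\ref{prop:T} and the K\"unneth formula, the compactly supported cohomology of the stratum vanishes in degrees below
$$
\frac{2(d-e)}{5}+e(e+1)\geq\frac{2d}{5}.
$$
This proves the assertion on relative homology.
The varieties $X_d$ are connected and simply connected~\cite{Lawson}, so the relative Hurewicz theorem gives the assertion on homotopy.
The relative groups of $(X_\infty,X_d)$ then vanish in degrees below $2(d+1)/5$, which yields the stated isomorphisms.

Finally, a cycle close to a submanifold of multiplicity one is locally a one-sheeted cover of it, and so is a nearby submanifold.
The smooth rational curves of degree $d$ other than $\ell$ therefore form an open subset $O\subset X_d$.
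It is irreducible of dimension $4d$ and disjoint from $X_{d-1}$.
The fundamental class of its closure has nonzero image under $H_{8d}(X_d,X_{d-1})\to H^{\mathrm{BM}}_{8d}(O)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:betti}]
The rational cohomology of $K(\ZZ,2)\times K(\ZZ,4)$ is a polynomial ring on generators of degrees two and four.
Theorem~\ref{thm:stability} gives the Betti numbers and the lower bound.
The upper bound is the theorem of Chen and Hu that $b_{8d-37}(X_d)\geq2$ for $d\geq13$~\cite[Thm.~1.2]{ChenHuOdd}.
\end{proof}

\begin{remark}
The factor $1/5$ enters only through Proposition~\ref{prop:local}(ii).
If the sheaves $K[n]$ of Section~\ref{sec:local} were always perverse for $r=2$,
the same proofs would give Lawson's range $2d$ for space curves.
We do not know whether they are.
\end{remark}

\subsection{Veronese varieties}

\begin{proof}[Proof of Proposition~\ref{prop:veronese}]
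Let $Z\subset\PP^{119}$ be the image of $\PP^{14}$ under the complete system of quadrics.
It has degree $2^{14}=16384$.
The embedding is linearly normal and $H^1(Z,\cO_Z)=H^1(Z,T_Z)=0$.
By the Euler and normal sequences, every section of the normal bundle comes from a vector field on $\PP^{119}$.
As above, the cycles near $Z$ are submanifolds.
The $\operatorname{PGL}_{120}$-orbit $O$ of $Z$ is therefore open in the Chow variety, and its dimension is
$$
120^2-15^2=14175 .
$$
The fundamental class of its closure has nonzero image in $H^{\mathrm{BM}}_{28350}(O)$.
Every class in the image of $s_*$ has zero image there, because no cycle in $O$ contains a $14$-plane.
Thus $s_*$ is not surjective on $H_{28350}$.
\end{proof}

\end{document}
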